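\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcounter{intronum}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmi}[intronum]{Theorem}
\newtheorem{cori}[intronum]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{constr}[thm]{Construction}

\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\diam}{diam}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cuco}{\mathcal X}
\newcommand{\h}{\mathfrak h}
\newcommand{\Sk}{\mathfrak S}
\newcommand{\gate}{\mathfrak g}
\newcommand{\W}{\mathcal W}

\begin{document}
\title[Cubulated and Helly admissible groups]{Cubulations and Helly graphs for graph manifolds and admissible groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

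\begin{abstract}
Admissible groups, introduced by Croke and Kleiner, generalize graph manifold groups. We show that an admissible group is cocompactly cubulated if and only if it is chargeless and the hyperbolic quotients of its vertex groups are cocompactly cubulated. A nonzero charge even prevents a finite-index subgroup from embedding in a cocompactly cubulated group without $\Z^3$. We also prove that every admissible group, whatever its charges, acts geometrically on a Helly graph. Hence a closed orientable $3$--manifold has biautomatic fundamental group if and only if it has no Nil or Sol summand.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
A group is \emph{cocompactly cubulated} if it acts geometrically, i.e.\ properly and cocompactly, on a CAT(0) cube complex. By a \emph{graph manifold} we mean a compact orientable irreducible $3$--manifold, with empty or toral boundary, that is neither Seifert-fibred nor Sol and whose JSJ pieces are all Seifert-fibred.

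Hagen and Przytycki proved that a graph manifold group is virtually cocompactly cubulated if and only if the manifold is chargeless, and that it is then virtually compact special \cite{HP}. Tidmore extended this to mixed manifolds \cite{Tid}. Both constructions use immersed surfaces.

We strengthen the characterization in \cite{HP} in three ways. We extend it from $3$--manifolds to all admissible groups, we remove the cocompactness hypothesis from the obstruction, and we show that the obstruction disappears if cube complexes are replaced with Helly graphs. The following definition is slightly more general than the one in \cite{CK}.

\begin{defn}\label{def:admissible}
A group $G$ is \emph{admissible} if it acts on a tree $T$, with at least one edge and finitely many orbits of edges, and there is an equivariant choice of infinite cyclic normal subgroups $Z_v$ of the vertex stabilizers $G_v$ such that:
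\begin{enumerate}[(a)]
\item each $H_v=G_v/Z_v$ is a non-elementary hyperbolic group;
\item for each edge $vw$ we have $Z_v\cap Z_w=\{1\}$, and $Z_vZ_w$ is a finite-index subgroup of $G_{vw}=G_v\cap G_w$;
\item for distinct neighbors $w,w'$ of $v$, the groups $G_{vw},G_{vw'}$ are not commensurable.
\end{enumerate}
Inversions are allowed. Let $G_v^+$ be the centralizer of $Z_v$ in $G_v$; by (b) it contains $Z_w$ for each neighbor $w$. We call $G$ \emph{chargeless} if for each $v$ some homomorphism $G_v^+\to\Z$ is nontrivial on $Z_v$ and trivial on all these $Z_w$.
\end{defn}

Graph manifold groups are admissible. The tree is dual to the lifts of the tori and Klein bottles of the geometric decomposition, $Z_v$ is generated by a regular fiber, and $H_v$ is a Fuchsian orbifold group, hence cocompactly cubulated. For a block with orientable base and disjoint from $\partial M$, the required homomorphism exists exactly when a combination of the adjacent fibers, with nonzero coefficients, is null-homologous in the block. For a block meeting $\partial M$ it always exists. So we recover the notion of \cite{HP}, as formulated in \cite{Tid}. Our main theorem is the following.

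\begin{thmi}\label{thmi:main}
For an admissible group $G$, the following are equivalent.
\begin{enumerate}
\item $G$ is cocompactly cubulated.
\item $G$ is virtually cocompactly cubulated.
\item $G$ is chargeless and every $H_v$ is cocompactly cubulated.
\end{enumerate}
\end{thmi}

Munro and Petyt asked which free-by-cyclic groups are cocompactly cubulated \cite{MP}. By \cite{BGGH}, a virtually cocompactly cubulated free-by-cyclic group is unbranched, and an unbranched one of linear growth is virtually admissible, with all $H_v$ free. Theorem~\ref{thmi:main} therefore settles the virtual form of the question for linear growth: the group must be unbranched and chargeless, and this suffices.

The next result strengthens the obstruction of \cite{HP} already for graph manifolds.

\begin{thmi}\label{thmi:obstruction}
Let $G_0$ be a finite-index subgroup of an admissible group that is not chargeless.
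\begin{enumerate}
\item If $G_0$ acts with finite vertex stabilizers on a \textnormal{CAT(0)} cube complex, then the complex has three infinite families of hyperplanes such that any two hyperplanes from different families cross.
\item $G_0$ does not embed in any cocompactly cubulated group that contains no $\Z^3$.
\end{enumerate}
\end{thmi}

Admissible groups contain no $\Z^3$, so part (2) contains the obstruction of \cite{HP}. Liu showed that nonpositively curved graph manifold groups virtually embed in right-angled Artin groups \cite{Liu}. By part (2), the target can be two-dimensional only if the manifold is chargeless.

A connected graph is \emph{Helly} if every family of pairwise intersecting balls has a common vertex, and a group is \emph{Helly} if it acts geometrically on a Helly graph. Cocompactly cubulated groups and hyperbolic groups are Helly, and Helly groups are biautomatic \cite[Thms~1.1 and~1.5]{CCGHO}.

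\begin{thmi}\label{thmi:helly}
Every admissible group is Helly. In particular, every graph manifold group is Helly and biautomatic.
\end{thmi}

\begin{cori}\label{cori:3mfld}
Let $M$ be a closed orientable $3$--manifold. Then $\pi_1M$ is biautomatic if and only if no prime summand of $M$ is a Nil or Sol manifold. It is Helly if and only if, in addition, no prime summand is the flat manifold with holonomy $\Z/6$.
\end{cori}

Automaticity under the first condition goes back to \cite{ECH}. Biautomaticity of chargeless manifolds follows from \cite{HP,Tid,NR}, and we know of no earlier proof for all graph manifolds. The result closest to Theorem~\ref{thmi:helly} is that of Hagen, Russell, Sisto, and Spriano: admissible groups are hierarchically hyperbolic, and so act properly and coboundedly on injective spaces \cite{HRSS}. That property does not imply biautomaticity \cite{HV}.

We do not prove that the groups in Theorem~\ref{thmi:main} are virtually compact special; for graph manifolds this is part of \cite{HP}. Nor do we treat free-by-cyclic groups of superlinear growth.

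\medskip
\noindent\textbf{Organization.} In Section~\ref{sec:chargeless} we cubulate chargeless groups. The walls alternate between horizontal and vertical pieces, like the turbine surfaces of \cite{HP}, and are assembled by matching, as in \cite{HsuWise}. The numbers of pieces are balanced by a tubing construction, related to \cite{Gitik,FH}. In Section~\ref{sec:converse} we prove Theorem~\ref{thmi:obstruction} and complete the proof of Theorem~\ref{thmi:main}, using transfer characters \cite{Cor} and median minimal sets \cite{Gen}. Section~\ref{sec:criterion} contains a variant of the criterion of Lang \cite{Lang} and of \cite[Thm~1.2]{CCGHO} that applies to non-geodesic metrics. In Section~\ref{sec:helly} we build such a metric by gluing twisted $\ell^1$--products along gated planes. The twisting plays the role of the quasimorphisms in \cite{HRSS}, and the gluing was suggested by \cite{Miesch}.

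\medskip
\noindent\textbf{Prerequisites.} We use basic properties of hyperbolic spaces, quasiconvex subsets, and nearest-point projections, as well as Sageev's dual cube complex \cite{HruskaWise}. Cube complexes carry the combinatorial metric. An action is \emph{cofinite} if it has finitely many orbits.

\section{Chargeless admissible groups}\label{sec:chargeless}
This section proves the implication $(3)\Rightarrow(1)$ of Theorem~\ref{thmi:main}.

\subsection{Preliminaries}
From now on $G$ is admissible and $z_v$ is a generator of $Z_v$. Objects indexed by vertices or oriented edges of $T$ are chosen for orbit representatives and then transported by $G$. The groups $P_{vw}=G_{vw}/Z_v<H_v$ are two-ended. By (c), the intersection $P_{vw}\cap P_{vw'}$ is finite for $w\neq w'$. So representatives of their conjugacy classes form an almost malnormal family of quasiconvex subgroups.

\begin{lem}\label{lem:centralizer}
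The centralizer in $G$ of a nontrivial $z\in Z_v$ is $G_v^+$. The group $G$ contains no $\Z^3$.
\end{lem}

\begin{proof}
The element $z$ fixes each neighbor $w$ of $v$. Its image in $H_w$ is an infinite-order element of $P_{wv}$, so it lies in no other $P_{wu}$. Thus the fixed set of $z$ is the star of $v$, and the first assertion follows. A copy of $\Z^3$ would either virtually fix a vertex, or have a rank two subgroup fixing a line. But abelian subgroups of $G_v$ have rank at most two, and $G_{vw}\cap G_{vw'}$ is virtually cyclic for $w\neq w'$.
\end{proof}

\begin{constr}[Base graph]\label{constr:base}
For each oriented edge $vw$ choose a simplicial line $L_{vw}$ with an action of $G_{vw}$ in which $Z_v$ acts trivially and $z_w$ translates by $\lambda>0$. This is possible since $P_{vw}$ is two-ended, and after subdividing we can take the same $\lambda$ for all edges. Let $Y_v$ be a connected graph obtained from $\bigsqcup_wL_{vw}$ by adding finitely many $H_v$--orbits of edges, called \emph{bridges}, each joining two distinct lines. By a \emph{line} of $Y_v$ we always mean one of the $L_{vw}$.

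The group $H_v$ acts geometrically on $Y_v$. Hence $Y_v$ is hyperbolic and its lines are uniform quasigeodesics. Let $\pi_L$ be a nearest-point projection to the line $L$. By malnormality there is $D$ with $\diam\pi_L(L')\leq D$ for all lines $L'\neq L$. After increasing $D$, we also have the standard inequality
\begin{equation}\label{eq:behrstock}
d\big(\pi_{L'}(y),\pi_{L'}(L)\big)>D\quad\Longrightarrow\quad d\big(\pi_L(y),\pi_L(L')\big)\leq D.
\end{equation}
\end{constr}

\subsection{Halfspaces}
The \emph{frontier} $\partial A$ of a set $A$ of vertices of a graph consists of the endpoints of the edges with exactly one endpoint in $A$.

\begin{defn}[Halfspace]
A set $A$ of vertices of $Y_v$ is a \emph{halfspace} if $\partial A$ is nonempty and quasiconvex and $\Stab A<H_v$ acts cofinitely on $\partial A$. It \emph{cuts} a line $L$ if it contains a ray of $L$ and is disjoint from an opposite ray.
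\end{defn}

If $\Stab A\cap\Stab L$ is infinite, then $A\cap L$ is periodic and $A$ does not cut $L$. Otherwise each neighborhood of $L$ meets $\partial A$ in a finite set, so $\pi_L(\partial A)$ is bounded. Only finitely many $\Stab A$--orbits of lines meet $\partial A$. Thus, when dealing with finitely many orbits of halfspaces, we can assume that $\diam\pi_L(\partial A)\leq D$ whenever $A$ cuts $L$.

Suppose that $H_v$ acts geometrically on a CAT(0) cube complex. After subdividing the complex, there is an equivariant map from the vertices of $Y_v$ to its vertices. The nontrivial preimages of cubical halfspaces form a cofinite family $\mathcal A_v$ of halfspaces of $Y_v$, closed under complements. Since the map is a quasi-isometry, the number of members of $\mathcal A_v$ separating two vertices tends to infinity with their distance. Each line $L_{vw}$ is cut by a member of $\mathcal A_v$, namely by one coming from a hyperplane crossing an axis of $z_w$.

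\begin{lem}\label{lem:tubing}
If a halfspace $A_0$ of $Y_v$ cuts a line $L_0$, then there is a halfspace that cuts $L_0$ and cuts no line outside the orbit $H_vL_0$.
\end{lem}

\begin{proof}
Call the lines outside $H_vL_0$ \emph{bad}. Fix a large $k$, and for $L=L_{vw}$ let $C_L$ be the image of $\langle z_w^k\rangle$ in $H_v$. Consider the equivalence relation on $H_vA_0$ generated by declaring $A\sim cA$ whenever $A$ cuts a bad line $L$ and $c\in C_L$. This relation is $H_v$--invariant. Let $\mathcal S$ be the class of $A_0$ and let $Q$ be the stabilizer of $\mathcal S$. Then $Q$ is transitive on $\mathcal S$. It contains $\Stab A_0$, and it contains $C_L$ for each bad line $L$ cut by a member of $\mathcal S$. So $Q$ acts cofinitely on the union $U$ of these lines and the frontiers of the members of $\mathcal S$.

Every member of $\mathcal S-\{A_0\}$ is the last term of a sequence $A_0,A_1,\dots,A_n$ in which $A_{i-1}$ cuts a bad line $L_i$, we have $A_i=c_iA_{i-1}$ with $1\neq c_i\in C_{L_i}$, and $L_i\neq L_{i+1}$. Write $\pi_i=\pi_{L_i}$. The sets $\pi_i(\partial A_{i-1})$ and $\pi_i(\partial A_i)$ have diameter at most $D$, and their distance is as large as we wish if $k$ is large.

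Let $y\in\partial A_n$. We check by downward induction on $i$ that $\pi_i(y)$ is within $2D$ of $\pi_i(\partial A_i)$. For $i=n$ this is clear. Assume it for $i+1$. Since $L_i$ meets $\partial A_i$, the set $\pi_{i+1}(L_i)$ meets $\pi_{i+1}(\partial A_i)$, and so is far from $\pi_{i+1}(y)$. By~\eqref{eq:behrstock}, $\pi_i(y)$ is within $D$ of $\pi_i(L_{i+1})$, which meets $\pi_i(\partial A_i)$. This completes the induction. Symmetrically, for $x\in\partial A_0$ the point $\pi_i(x)$ is within $2D$ of $\pi_i(\partial A_{i-1})$.

We draw two conclusions. First, $\pi_i(x)$ and $\pi_i(y)$ are far apart, so a geodesic from $x$ to $y$ passes uniformly close to each term of the sequence
\[x,\ \pi_1(x),\ \pi_1(y),\ \pi_2(x),\ \dots,\ \pi_n(y),\ y.\]
Consecutive terms are uniformly close to a common $\partial A_i$ or $L_i$, and these sets are uniformly quasiconvex. Hence the geodesic stays uniformly close to $U$, and $Q$ is quasiconvex. Secondly, $\partial A_n$ is disjoint from $L_0$. Indeed, $L_0\neq L_1$ and $L_0$ meets $\partial A_0$, so $\pi_1(L_0)$ is within $D$ of $\pi_1(\partial A_0)$ and cannot contain $\pi_1(y)$.

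Any two vertices are separated by finitely many members of $\mathcal S$. Let $A'$ be the set of vertices separated from a fixed vertex by an odd number of them. By the second conclusion, $A'$ cuts $L_0$. A subgroup of index at most two in $Q$ preserves $A'$, and $\partial A'\subset U$. So $A'$ is a halfspace.

Let $L$ be a bad line. If $Q\cap\Stab L$ is infinite, then $A'$ does not cut $L$. Otherwise no member of $\mathcal S$ cuts $L$, and $L\cap U$ is finite. Then only finitely many members of $\mathcal S$ have frontier meeting $L$, and each has both ends of $L$ on the same side. Again $A'$ does not cut $L$.
\end{proof}

\subsection{Walls}
For the rest of this section, assume that $G$ is chargeless and that each $H_v$ is cocompactly cubulated.

\begin{lem}\label{lem:labels}
Each $G_v$ acts on a simplicial line $R_v$ so that $z_v$ translates by $\lambda>0$ and $Z_w$ acts trivially for all neighbors $w$ of $v$. Moreover, there are finite-index normal subgroups $N_v\lhd G_v$ with $N_v\cap G_{vw}=\langle z_v^N,z_w^N\rangle$ for all $w$. The integers $\lambda,N>0$ do not depend on $v$.
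\end{lem}

\begin{proof}
Let $G_v^+$ act by translations via the homomorphism $\phi$ of Definition~\ref{def:admissible}. If there is $t\in G_v-G_v^+$, first replace $\phi$ with $g\mapsto\phi(g)-\phi(tgt^{-1})$. Then conjugation by $t$ negates $\phi$, so $\phi(t^2)=0$ and we can let $t$ act by $s\mapsto -s$. Subdividing gives a common $\lambda$.

We use the following consequence of Agol's theorem \cite{Agol} and Wise's Malnormal Special Quotient Theorem \cite{Wise}; see \cite[Thm~1.4]{She}. Let $\{P_i\}$ be a finite almost malnormal family of quasiconvex subgroups of a cocompactly cubulated hyperbolic group $H$. Then there are finite-index subgroups $\dot P_i<P_i$ such that, for any finite-index $P_i'\lhd P_i$ contained in $\dot P_i$, some finite-index $H'\lhd H$ satisfies $H'\cap P_i=P_i'$ for all $i$.

So for sufficiently divisible $N$ there are finite-index $H_v'\lhd H_v$ meeting each $P_{vw}$ in the image of $\langle z_w^N\rangle$. Let $N_v$ consist of the elements that map into $H_v'$ and translate $R_v$ by a multiple of $N\lambda$.
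\end{proof}

In Construction~\ref{constr:base} we now take $L_{vw}$ to be a copy of $R_w$. Let $\Gamma_v$ be the Cartesian product graph $Y_v\times R_v$. Form $\Gamma$ from $\bigsqcup_v\Gamma_v$ by joining $(x,s)\in L_{vw}\times R_v$ to $(s,x)\in L_{wv}\times R_w$ by an edge, for all $vw$ and all vertices $x,s$. Then $G$ acts geometrically on the connected graph $\Gamma$.

\begin{defn}[Piece]
A \emph{horizontal piece} at $v$ is the product of $Y_v$ with a ray of $R_v$. It \emph{crosses} every edge of $T$ at $v$. A \emph{vertical piece} at $v$ is a set $A\times R_v$, where $A$ is a halfspace. It \emph{crosses} $vw$ if $A$ cuts $L_{vw}$. A \emph{labelled piece} is a piece at $v$ together with an element of $G_v/N_v$. Frontiers of pieces are taken in $\Gamma_v$.
\end{defn}

\begin{constr}[Walls]\label{constr:walls}
For each orbit of oriented edges $vw$, use Lemma~\ref{lem:tubing} to choose a halfspace of $Y_v$ that cuts $L_{vw}$ and no line outside its orbit. Let $\mathcal A_{vw}$ consist of its $H_v$--translates and their complements. Let $\mathcal P$ be the $G$--set formed of $a$ copies of all labelled pieces coming from the families $\mathcal A_v$, of $b$ copies of all labelled horizontal pieces, and of $c_{vw}$ copies of all labelled pieces coming from $\mathcal A_{vw}$. We specify these numbers in a moment.

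Fix an oriented edge $vw$. We compare two $G_{vw}$--sets: the vertical members of $\mathcal P$ at $v$ that cross $vw$, and the horizontal members of $\mathcal P$ at $w$. A member of either set selects an end of $L_{vw}=R_w$, namely the one contained in its halfspace or ray. By Lemma~\ref{lem:labels}, the stabilizer in $G_{vw}$ of each member is $\langle z_v^N\rangle$. The numbers of orbits in the two sets are
\[a\,n_{vw}+c_{vw}\,m_{vw}\qquad\text{and}\qquad b\,k_{vw},\]
where $n_{vw},m_{vw},k_{vw}$ are positive integers independent of the numbers of copies. Let $a$ be a common multiple of all $m_{vw}$, and let $b$ be a large multiple of $a$. We can then choose $c_{vw}\geq0$ making the two numbers equal.

If $G_{vw}$ exchanges the ends of $R_w$, then each orbit has a member selecting a given end. If not, then taking complements shows that, in both sets, half of the orbits select each end. In either case there is a $G_{vw}$--equivariant bijection between the two sets that preserves the selected end. We choose these bijections $G$--equivariantly and call corresponding members \emph{matched}.

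Let $\W$ be a component of the graph with vertex set $\mathcal P$ whose edges are the matched pairs. Each member of $\mathcal P$ has exactly one match across each edge that it crosses. So $\W$ maps locally injectively to $T$, and hence isomorphically onto a subtree $T_\W$.

Define a set $W$ of vertices of $\Gamma$ as follows. For $v\in T_\W$, let $W\cap\Gamma_v$ be the piece of $\W$ at $v$. Suppose that $v\in T_\W$ has a neighbor $w\notin T_\W$. Then the piece at $v$ is $A\times R_v$, where $A$ does not cut $L_{vw}$. If $L_{vw}-A$ is finite, put in $W$ all $\Gamma_u$ with $u$ on the $w$ side of $vw$; otherwise put none of their vertices in $W$.

The \emph{walls} of $\Gamma$ are the partitions given by the sets $W$, together with the partitions given by the edges of $T$.
\end{constr}

The implication $(3)\Rightarrow(1)$ follows from the next statement.

\begin{prop}\label{prop:cubulation}
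The group $G$ acts geometrically on the cube complex dual to the walls of $\Gamma$.
\end{prop}

Let $\Sigma_\W$ be the union of the frontiers of the pieces of $\W$.

\begin{lem}\label{lem:frontier}
There are finitely many orbits of components $\W$, and $\Stab\W$ acts cofinitely on $\Sigma_\W$. For some uniform $r$, the $r$--neighborhood of $\Sigma_\W$ is connected and contains $\partial W$.
\end{lem}

\begin{proof}
The group $G$ acts cofinitely on $\mathcal P$ and on the matched pairs. An element taking a member of $\W$ to a member of $\W$ stabilizes $\W$, and the stabilizer of a labelled piece is cofinite on its frontier. This gives the first sentence.

Frontiers of pieces are uniformly coarsely connected. For a matched pair across $vw$, the halfspace and the ray differ on $L_{vw}$ in a finite set. Since there are finitely many orbits of matched pairs, the two frontiers come uniformly close, and the part of $\partial W$ arising from edges of $\Gamma$ over $vw$ is uniformly close to them.

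Now suppose that the piece $A\times R_v$ does not cross $vw$. If $L_{vw}$ misses $\partial A$, then no edge of $\Gamma$ over $vw$ leaves $W$. The remaining lines lie in finitely many $\Stab A$--orbits. For each of them, either $\Stab A\cap\Stab L_{vw}$ is infinite and $L_{vw}$ lies in a bounded neighborhood of $\partial A$, or else one of $L_{vw}\cap A$ and $L_{vw}-A$ is finite. In both cases the edges over $vw$ that leave $W$ are uniformly close to $\partial A\times R_v$.
\end{proof}

In particular, each ball of $\Gamma$ meets $\Sigma_\W$ for only finitely many $\W$. So two vertices are separated by finitely many walls, and the dual cube complex is defined.

\begin{lem}\label{lem:crossing}
If the walls of $\W$ and $\W'$ cross, then $T_\W\cap T_{\W'}\neq\emptyset$. For every vertex $v$ of this intersection, the frontiers of the two pieces at $v$ are at uniformly bounded distance in $\Gamma_v$.
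\end{lem}

\begin{proof}
If an edge of $T$ separates the two subtrees, then $W$ is constant on one side of it and $W'$ on the other, so the walls do not cross.

The $r$--neighborhoods of $\Sigma_\W$ and $\Sigma_{\W'}$ intersect. Otherwise, being connected, they lie in $W'$ and $W$ respectively, after passing to complements. Then the complement of $W\cup W'$ has empty frontier, and so is empty. Thus a path of length at most $2r$ joins $\Sigma_\W$ to $\Sigma_{\W'}$. It visits some $\Gamma_u$ with $u\in T_\W\cap T_{\W'}$. By cofiniteness, the frontiers of the pieces at $u$ are uniformly close in $\Gamma_u$.

A horizontal and a vertical frontier at the same vertex intersect. Since the types of pieces alternate along each subtree, we can assume that $\W$ and $\W'$ have the same type at every common vertex. Let $xy$ be a common edge with vertical pieces $A\times R_x$ and $A'\times R_x$ at $x$, and let $L=L_{xy}$. The set $\pi_L(\partial A)$ has diameter at most $D$, contains a point of $\partial A$, and is uniformly close to the endpoint of the matched ray. The same holds for $A'$. As $\pi_L$ is coarsely Lipschitz, a bound on the distance between the frontiers at one of $x,y$ gives a bound at the other.

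If the subtrees share a second edge $xy'$, then $\pi_L(\partial A)$ and $\pi_L(\partial A')$ both meet the bounded set $\pi_L(L_{xy'})$. In that case the frontiers at $x$ are uniformly close, with no further hypothesis. The path from $v$ to $u$ either has length at most two, or has such a vertex $x$ within distance two of $v$. So the bound reaches $v$ in at most two steps.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cubulation}]
Consider a finite family of pairwise crossing walls. By Lemma~\ref{lem:crossing}, their subtrees have a common vertex $v$. At most one wall comes from an edge of $T$. If there is one, all the subtrees contain that edge. We then take it to be $vw$, and treat $L_{vw}\times R_v$ as one more vertical frontier; it meets all the others.

The horizontal frontiers at $v$ are uniformly close to a single level $Y_v\times\{s\}$. The vertical ones project to uniformly quasiconvex, pairwise uniformly close subsets of $Y_v$. Some point $y$ is uniformly close to all these subsets: fix a basepoint, choose the subset farthest from it, and project the basepoint to that subset. Hence all the frontiers pass uniformly close to $(y,s)$. It follows that there are finitely many orbits of families of pairwise crossing walls. So the dual complex is finite-dimensional and the action is cocompact \cite[Lem~7.2]{HruskaWise}.

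Let $S$ be the stabilizer of a vertex of the dual complex. The number of walls separating two points of a given $S$--orbit in $\Gamma$ is bounded. Hence $S$ has bounded orbits in $T$, and a subgroup of index at most two fixes a vertex $v$. All horizontal pieces at $v$, and all pieces coming from $\mathcal A_v$, extend to walls. So this subgroup has bounded orbits in both $R_v$ and $Y_v$, and is finite.
\end{proof}

\section{Cocompactly cubulated admissible groups}\label{sec:converse}
Here we prove Theorem~\ref{thmi:obstruction} and the implication $(2)\Rightarrow(3)$ of Theorem~\ref{thmi:main}. Let $G_0<G$ have finite index and act with finite vertex stabilizers on a CAT(0) cube complex $\cuco$. We replace $\cuco$ with its cubical subdivision, which does not affect either statement. Then every infinite-order element translates along a combinatorial geodesic \cite[Thm~1.4]{Haglund}. In this section, halfspaces are cubical halfspaces, viewed as sets of vertices.

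\subsection{Slopes}
Fix a vertex $o$. For $g\in G_0$ of infinite order, let $\Sk(g)$ be the set of halfspaces that contain $g^no$ but not $g^{-n}o$ for all large $n$.

\begin{lem}\label{lem:flux}
The set $\Sk(g)$ is nonempty, independent of $o$, and a finite union of infinite $\langle g\rangle$--orbits. The centralizer $C$ of $g$ in $G_0$ preserves $\Sk(g)$. There is a homomorphism $\phi_g\colon C\to\Z$ with $\phi_g(g)>0$ that vanishes on every element fixing all members of $\Sk(g)$.
\end{lem}

\begin{proof}
The $\langle g\rangle$--translates of $\h\in\Sk(g)$ are distinct, so only finitely many separate two given vertices. Hence $\Sk(g)$ is independent of $o$, and therefore $C$--invariant. Taking $o$ on an axis shows that it is nonempty. Each orbit has a member separating $o$ from $go$, so there are finitely many orbits. Put
\[\phi_g(c)=\sum_{\h\in\Sk(g)}\big(\mathbf 1_\h(co)-\mathbf 1_\h(o)\big).\]
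The sum is finite, and it is additive in $c$ because $\Sk(g)$ is $C$--invariant. For $c=g$ it telescopes to $1$ on each orbit. If $c$ fixes $\h$, the term for $\h$ is zero.
\end{proof}

Let $J<G_0$ be isomorphic to $\Z^2$, and let $\Sk(J)$ be the union of the sets $\Sk(g)$ over nontrivial $g\in J$. For $\h\in\Sk(J)$, consider $J_\h=\{j\in J: jo\in\h\}$. Finitely many halfspaces separate $o$ from its translates by the generators of $J$. So the frontier of $J_\h$ in the Cayley graph of $J$ is cofinite under the stabilizer of $\h$ in $J$. This stabilizer has infinite index. It is nontrivial, since $J$ is one-ended and $J_\h$ and its complement are infinite. Hence the frontier lies in a strip, and $J_\h$ agrees outside that strip with a half-plane $\{\alpha>0\}$, for a nonzero homomorphism $\alpha\colon J\to\Z$.

We call $\alpha$, defined up to positive scaling, the \emph{slope} of $\h$. For nontrivial $j\in J$, we have $\h\in\Sk(j)$ exactly when $\alpha(j)>0$, and a nonzero power of $j$ fixes $\h$ exactly when $\alpha(j)=0$. Translating by $J$ preserves slopes, and halfspaces with linearly independent slopes cross. By Lemma~\ref{lem:flux}, there are at least two independent slopes.

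\begin{defn}[Thin action]
The action is \emph{thin} if no $\Sk(J)$ contains three infinite families of halfspaces such that any two members of different families cross.
\end{defn}

\begin{lem}\label{lem:thin}
If the action of $G_0$ extends to a geometric action on $\cuco$ of a group containing no $\Z^3$, then it is thin.
\end{lem}

\begin{proof}
We use the cubical flat torus theorem \cite[Thm~3.6]{WW}. In a group acting geometrically on $\cuco$, let $J$ be an abelian subgroup of rank $n$ with no finite-index subgroup contained in an abelian subgroup of higher rank. Then $J$ acts cocompactly on a convex subcomplex that is a product of $n$ complexes quasi-isometric to $\R$.

So any $J\cong\Z^2$ acts cocompactly on such a product $\mathcal C_1\times\mathcal C_2$. A member of $\Sk(J)$ comes from a hyperplane of some $\mathcal C_i$ with points arbitrarily far from it on both sides. Such a hyperplane is bounded, so it crosses finitely many hyperplanes of $\mathcal C_i$. Among three infinite families, two have infinitely many members coming from the same factor, and these cannot all cross.
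\end{proof}

\begin{lem}\label{lem:one_slope}
Suppose that the action is thin and that $J\cong\Z^2$ contains a nontrivial $z\in Z_v$. Then all slopes on $J$ that do not vanish on $z$ are proportional. In particular, some slope vanishes on $z$.
\end{lem}

\begin{proof}
Otherwise there are $\h_1,\h_2\in\Sk(z)$ with independent slopes on $J$. The centralizer $C=G_v^+\cap G_0$ of $z$ permutes $\Sk(z)$, commuting with $z$. Since $\Sk(z)$ is a finite union of free $\langle z\rangle$--orbits, $C$ acts on it through a virtually abelian group. But $C$ contains a non-abelian free group that embeds in $H_v$. So some $g\in C$, of infinite order in $H_v$, fixes every member of $\Sk(z)$.

Let $J'=\langle z,g\rangle\cong\Z^2$ and choose $\h_3\in\Sk(g)$. The slopes of $\h_1,\h_2$ on $J'$ vanish on $g$, and the slope of $\h_3$ does not. Thus the families $\langle z\rangle\h_1$, $\langle z\rangle\h_2$, $\langle g\rangle\h_3$ in $\Sk(J')$ cross each other, contradicting thinness.
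\end{proof}

\subsection{Vanishing of charges}
\begin{proof}[Proof of Theorem~\ref{thmi:obstruction}]
By Lemma~\ref{lem:thin}, both parts follow if we show that $G$ is chargeless whenever the action is thin. Let $z$ generate $Z_v\cap G_0$. For a neighbor $w$ of $v$, let $z'$ generate $Z_w\cap G_0$, and put $J=\langle z,z'\rangle$.

Suppose that some slope on $J$ is nonzero on both $z$ and $z'$. By Lemma~\ref{lem:one_slope}, applied at $v$ and at $w$, an independent slope vanishes on both, which is absurd. So the slope of each member of $\Sk(z)$ vanishes on $z'$. As $\Sk(z)$ consists of finitely many $\langle z\rangle$--orbits, one nonzero power of $z'$ fixes all its members. Lemma~\ref{lem:flux} gives $\phi_z(z')=0$, while $\phi_z(z)>0$.

Let $\phi\colon G_v^+\to\Z$ be the transfer of $\phi_z$ from $G_v^+\cap G_0$. On the normal core of that subgroup, $\phi$ is the sum of the conjugates of $\phi_z$ by coset representatives. These conjugations fix $z$ and permute the groups $Z_w$. Hence $\phi$ is nontrivial on $Z_v$ and trivial on each $Z_w$.
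\end{proof}

\subsection{Cubulating the quotients}
\begin{prop}\label{prop:quotient}
If $G_0$ acts geometrically on $\cuco$, then each $H_v$ is cocompactly cubulated.
\end{prop}

\begin{proof}
The action is thin by Lemmas~\ref{lem:centralizer} and~\ref{lem:thin}. Let $z$ generate $Z_v\cap G_0$ and let $C=G_v^+\cap G_0$ be its centralizer. Let $\mathcal M$ be the set of vertices $x$ such that every halfspace containing $zx$ but not $x$ lies in $\Sk(z)$. This set is $C$--invariant, contains an axis of $z$, and is closed under medians.

For $x\in\mathcal M$, the distance $d(x,zx)$ is the number of $\langle z\rangle$--orbits in $\Sk(z)$. Write $x=gy$ with $g\in G_0$ and $y$ in a fixed finite set. By properness, $g^{-1}zg$ takes finitely many values. Hence $C$ acts cofinitely on $\mathcal M$. Since $C$ is finitely generated, there is $r$ such that any two points of $\mathcal M$ are joined by a sequence in $\mathcal M$ with steps of length at most $r$.

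Identify two points of $\mathcal M$ if all halfspaces separating them lie in $\Sk(z)\cup\Sk(z^{-1})$. The quotient $\overline{\mathcal M}$ is a median algebra with finite intervals, and so is the vertex set of a CAT(0) cube complex \cite{Roller}. The finite-index subgroup $C/\langle z\rangle$ of $H_v$ acts cofinitely on $\overline{\mathcal M}$.

This action is also cofinite on edges. Indeed, let $x,y\in\mathcal M$ have adjacent images, and join them by a sequence as above. Replace each term by its median with $x$ and $y$. The steps still have length at most $r$, and now each term has the same image as $x$ or as $y$. So the edge lifts to a pair of points of $\mathcal M$ at distance at most $r$.

Let $g\in C$ have infinite order modulo $\langle z\rangle$. By Lemma~\ref{lem:one_slope}, some slope on $\langle z,g\rangle$ vanishes on $z$. The corresponding halfspace lies outside $\Sk(z)\cup\Sk(z^{-1})$ and separates $g^nx$ from $g^{-n}x$ for large $n$. So $g$ fixes no point of $\overline{\mathcal M}$. The vertex stabilizers are therefore torsion subgroups of a hyperbolic group, hence finite. Thus $C/\langle z\rangle$ acts geometrically on this cube complex. Finally, a virtually cocompactly cubulated hyperbolic group is cocompactly cubulated \cite[Lem~7.14]{Wise}.
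\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmi:main}]
The implication $(1)\Rightarrow(2)$ is trivial, and $(3)\Rightarrow(1)$ is Proposition~\ref{prop:cubulation}. Assuming (2), the group $G$ is chargeless by Lemma~\ref{lem:centralizer} and Theorem~\ref{thmi:obstruction}(2), and Proposition~\ref{prop:quotient} gives the rest of (3).
\end{proof}

\section{Constructing Helly graphs from metrics of finite type}\label{sec:criterion}
\begin{defn}[Coarsely Helly]
A metric space $X$ is \emph{coarsely Helly} if there is $C$ with the following property. If $S\subset X$ is finite and $r\colon S\to\R$ satisfies $r(x)+r(y)\geq d(x,y)$ for all $x,y\in S$, then some $p\in X$ satisfies $d(p,x)\leq r(x)+C$ for all $x\in S$.
\end{defn}

If balls are finite, the same then holds for infinite $S$. Geodesic hyperbolic spaces are coarsely Helly \cite[Prop~1.3]{Lang}.

\begin{defn}[Finite type]
A function on a product $S\times S'$ has \emph{finite type} if $S$ and $S'$ have finite partitions such that the function is constant on each product of parts. For $o\in X$ put
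\[\Pi_o(x,y)=d(x,o)+d(o,y)-d(x,y).\]
The space $X$ has \emph{finite type} if all the \emph{truncations} $\min\{R,\Pi_o\}$, with $R\in\Z$ and $o\in X$, have finite type.
\end{defn}

A function of finitely many functions of finite type has finite type. So does a bounded $\frac12\Z$--valued function depending on one of the two variables.

\begin{prop}\label{prop:criterion}
Let $X$ be a coarsely Helly metric space of finite type, with finite balls and with distances in $\frac12\Z$. A group acting on $X$ cofinitely by isometries, with finite stabilizers, is Helly.
\end{prop}

\begin{proof}
Rescale so that distances are integers. We use the discrete injective hull \cite[Sec~4]{CCGHO}, whose construction we recall. Among the functions $f\colon X\to\Z$ satisfying $f(x)+f(y)\geq d(x,y)$ for all $x,y$, let $E$ be the set of pointwise minimal ones. Equivalently,
\[f(x)=\max_{y\in X}\big(d(x,y)-f(y)\big)\qquad\text{for all }x\in X.\]
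Give $E$ the supremum metric. Then $x\mapsto d(x,\cdot)$ embeds $X$ isometrically in $E$, and $f$ is at distance $f(x)$ from the image of $x$.

Suppose that $f_i\in E$ and integers $r_i$ satisfy $r_i+r_j\geq\|f_i-f_j\|$. The function $\min_i(f_i+r_i)$ satisfies the defining inequalities, so it dominates some $f\in E$. The displayed formula gives $f\geq f_i-r_i$, whence $\|f-f_i\|\leq r_i$ for all $i$. Applied to two points, this shows that $E$ is the vertex set of a graph with its path metric. In general it shows that this graph is Helly.

For $f\in E$, the coarse Helly property gives $p\in X$ with $d(p,x)\leq f(x)+C$ for all $x$, that is, $f(p)\leq C$. So $E$ is within bounded distance of $X$, and it remains to show that balls of $E$ are finite.

Let $f(o)\leq R$ and put $g=f-d(o,\cdot)$. Then $|g|\leq R$ and
\[g(x)=\max_{y\in X}\big(-\Pi_o(x,y)-g(y)\big).\]
Terms with $\Pi_o(x,y)\geq 2R+1$ are smaller than $-R$, and remain so if $\Pi_o$ is replaced with $\min\{2R+1,\Pi_o\}$. So this replacement does not change the maximum. Hence $g$ is constant on the parts of a finite partition of $X$ depending only on $o$ and $R$. There are finitely many such $g$.
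\end{proof}

\section{Admissible groups are Helly}\label{sec:helly}
We now prove Theorem~\ref{thmi:helly}. Let $G$ be any admissible group, with lines and base graphs as in Construction~\ref{constr:base}. For an edge $vw$, the \emph{plane} $F_{vw}=F_{wv}$ is the set of points of $L_{vw}\times L_{wv}$ with coordinates in $\frac12\Z$, with the $\ell^1$--metric. Let $X$ be the disjoint union of the planes. The group $G$ acts on $X$ cofinitely with finite stabilizers. The \emph{block} $B_v\subset X$ is the union of the planes $F_{vw}$ over all neighbors $w$ of $v$. We first define a metric on each block.

\subsection{Twisted products}
Fix $v$ and write $Y=Y_v$ and $B=B_v$. For $L=L_{vw}$ write $F_L=F_{vw}$ and $L^\perp=L_{wv}$. A point $p\in F_L$ has a \emph{base coordinate} $\bar p\in L$ and a \emph{fiber coordinate} $s(p)\in L^\perp$. Identify the vertices of each $L^\perp$ with $\Z$ so that $z_v$ acts by $s\mapsto s+\lambda$. Then $g\in G_v$ maps each $L^\perp$ to $(gL)^\perp$ by a map $s\mapsto\pm s+t$, where the sign depends only on $g$.

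Decorate each bridge from $L$ to $L'$ with an integer translation $L^\perp\to L'^\perp$, using the inverse translation for the opposite direction. To do this equivariantly, replace each orbit of bridges with the $G_v$--orbit of one decorated bridge. Since $Z_v$ fixes decorated bridges, this only adds finitely many parallel copies of each bridge. For a path $\gamma$ in $Y$, let $\hol\gamma\in\Z$ be the sum of the translations on its bridges.

\begin{lem}\label{lem:holonomy}
There is $C$ such that, if $\gamma$ is a path with $n$ bridges joining vertices $x,y$ of the same line $L$, then
\[|x-y|\leq Cn+\operatorname{length}(\gamma\cap L)\qquad\text{and}\qquad|\hol\gamma|\leq Cn.\]
\end{lem}

\begin{proof}
Each bridge, and each segment of a line other than $L$, moves $\pi_L$ a bounded distance. This gives the first inequality.

Collapsing each line to a vertex yields a hyperbolic graph $\widehat Y$ \cite[Prop~7.12]{Bow}, in which $\gamma$ becomes a closed path of length $n$. By the linear isoperimetric inequality, this $1$--cycle is a sum of $O(n)$ embedded circuits of uniformly bounded length. Such a circuit lifts to a loop in $Y$ meeting each line in at most one segment. By the first inequality, these segments have bounded length. So there are finitely many orbits of such circuits. On $1$--cycles of $\widehat Y$ the function $\hol$ is linear and $|\hol|$ is $G_v$--invariant, which gives the second inequality.
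\end{proof}

From now on, give all bridges an integer length $K\geq 2C$, and measure distances and projections in $Y$ accordingly. For $\theta\in\{-1,0,1\}$ and vertices $x,y$ put
\[c_\theta(x,y)=\min_\gamma\big(|\gamma|+\theta\hol\gamma\big),\]
where $\gamma$ ranges over paths from $x$ to $y$. Thus $c_0=d_Y$.

Closed paths satisfy $|\hol\gamma|\leq|\gamma|/2$. So the minimum is attained. Moreover, comparing a minimizing path with a geodesic shows that its length is at most $3d_Y(x,y)$. The same holds for its subpaths, so minimizing paths are uniform quasigeodesics. By Lemma~\ref{lem:holonomy}, we have $c_\theta(x,y)=|x-y|$ for $x,y$ on the same line. Each $c_\theta$ satisfies the triangle inequality, and
\[c_\theta(y,x)=c_{-\theta}(x,y),\qquad c_\theta(x,y)+c_\theta(y,x)\leq 2d_Y(x,y).\]

Write $a\approx b$ if $|a-b|$ is bounded independently of the points and lines involved. If $m$ is uniformly close to a geodesic from $x$ to $y$, then it is uniformly close to each minimizing path, and hence
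\begin{equation}\label{eq:additive}
c_\theta(x,y)\approx c_\theta(x,m)+c_\theta(m,y).
\end{equation}

For distinct lines $L,L'$, let $u_L(L')$ be the midpoint of the smallest segment of $L$ containing all the points of $L$ nearest to $L'$. A geodesic from $x\in L$ to $y\in L'$ passes uniformly close to $u_L(L')$, and then to $u_{L'}(L)$. By~\eqref{eq:additive}, the minimum $c_\theta(L,L')$ of $c_\theta$ on $L\times L'$ exists, and
\begin{equation}\label{eq:lines}
c_\theta(x,y)\approx|x-u_L(L')|+c_\theta(L,L')+|y-u_{L'}(L)|.
\end{equation}

Put $\tau=\frac12(c_1-c_{-1})$, both for pairs of vertices and for pairs of distinct lines. This function is antisymmetric, and $\tau(x,y)\approx\tau(L,L')$ by~\eqref{eq:lines}. Applying~\eqref{eq:additive} at the center of a geodesic triangle gives $\tau(L,L')+\tau(L',L'')\approx\tau(L,L'')$. Fix a line $L_*$, and shift the identifications $L^\perp=\Z$ so that $|\tau(L_*,L)|\leq\frac12$ for all $L\neq L_*$. Then $\tau(L,L')$ is bounded.

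\begin{constr}[Metric on a block]\label{constr:block}
Keep the $\ell^1$--metric on each plane. For $p\in F_L$ and $q\in F_{L'}$ with $L\neq L'$, put
\begin{equation}\label{eq:metric}
d(p,q)=K_1+c_0(L,L')+|\bar p-u_L(L')|+|\bar q-u_{L'}(L)|+|s(q)-s(p)-\tau(L,L')|,
\end{equation}
where $K_1$ is a large positive integer. This formula is unaffected by shifting the identifications $L^\perp=\Z$, or by reversing all of them. So it is $G_v$--invariant. Its values lie in $\frac12\Z$.

The point $\gate_L(q)=\big(u_L(L'),\,s(q)-\tau(L,L')\big)\in F_L$ is a \emph{gate} for $q$, meaning that
\[d(q,p)=d\big(q,\gate_L(q)\big)+d\big(\gate_L(q),p\big)\qquad\text{for all }p\in F_L.\]
This gives the triangle inequality for triples with two points in the same plane. For $q\in F_L$ we set $\gate_L(q)=q$.

By~\eqref{eq:lines}, the quantity $d(p,q)-K_1$ differs from $d_Y(\bar p,\bar q)+|s(p)-s(q)|$ by an amount bounded independently of $K_1$. So for large $K_1$ the triangle inequality also holds for points in three distinct planes. We fix such a $K_1$. Then $d$ is a metric on $B$ with finite balls, and
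\begin{equation}\label{eq:product}
d(p,q)\approx d_Y(\bar p,\bar q)+|s(p)-s(q)|.
\end{equation}
\end{constr}

\begin{lem}\label{lem:block_helly}
The block $B$ is coarsely Helly.
\end{lem}

\begin{proof}
By~\eqref{eq:product}, it suffices to treat $Y\times\R$ with the $\ell^1$--metric. Consider finitely many points $(y_i,s_i)$ and radii $r_i$ with $d_{ij}+|s_i-s_j|\leq r_i+r_j$, where $d_{ij}=d_Y(y_i,y_j)$. Let $I_{ij}\subset\R$ be the interval with center $\frac12(s_i+s_j)$ and radius $\frac12(r_i+r_j-d_{ij})+\delta$, where $\delta$ is a four-point hyperbolicity constant of $Y$.

Given $i,j,k,l$, after possibly exchanging $k$ and $l$ we have $d_{ij}+d_{kl}\leq d_{ik}+d_{jl}+2\delta$. Hence
\[|s_i+s_j-s_k-s_l|\leq|s_i-s_k|+|s_j-s_l|\leq r_i+r_j+r_k+r_l-d_{ij}-d_{kl}+2\delta,\]
so $I_{ij}$ meets $I_{kl}$. Let $s$ lie in all the intervals. Since $|s-s_i|+|s-s_j|$ is the larger of $|s_i-s_j|$ and $|2s-s_i-s_j|$, the radii $r_i'=r_i-|s-s_i|+\delta$ satisfy $r_i'+r_j'\geq d_{ij}$. The coarse Helly property of $Y$ gives a point $y$, and $(y,s)$ is as required.
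\end{proof}

\begin{lem}\label{lem:narrow}
There is $C_1>0$ such that, for any line $L$ and any $p,q\in B$ with
\[d(p,F_L)+d(\gate_Lp,\gate_Lq)+d(q,F_L)-d(p,q)>C_1,\]
the base coordinates of $\gate_Lp$ and $\gate_Lq$ differ by at most $C_1$.
\end{lem}

\begin{proof}
The coordinates of $\gate_Lp$ are uniformly close to $\pi_L(\bar p)$ and $s(p)$, and likewise for $q$. By~\eqref{eq:product}, the left-hand side is, up to a bounded error,
\[d_Y(\bar p,L)+|\pi_L(\bar p)-\pi_L(\bar q)|+d_Y(\bar q,L)-d_Y(\bar p,\bar q).\]
By hyperbolicity, this is uniformly bounded once the two projections are far apart.
\end{proof}

\begin{lem}\label{lem:block_type}
The block $B$ has finite type.
\end{lem}

\begin{proof}
The difference $\Pi_o-\Pi_{o'}$ is a sum of two bounded functions of one variable. So on any product of subsets, the truncations of $\Pi_o$ all have finite type if those of $\Pi_{o'}$ do. The line $\frac12\Z$ has finite type, since $\Pi_0(a,b)$ is $2\min\{|a|,|b|\}$ if $ab>0$ and is $0$ otherwise. Hence planes have finite type. For $o',p\in F_L$ and any $q$ we have $\Pi_{o'}(p,q)=\Pi_{o'}(p,\gate_Lq)$. Thus the truncations of $\Pi_o$ have finite type on $F_L\times B$ and on $B\times F_L$, and we are free to discard finitely many planes.

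Fix $R$ and $o\in F_{L_0}$, where we can assume that $\bar o$ is a vertex. Take $\rho$ large compared with $R$, and discard the lines meeting the $\rho$--ball about $\bar o$. For each remaining line $L$, choose a vertex $m_L$ on a shortest path from $\bar o$ to $L$ with $|d_Y(\bar o,m_L)-\rho|\leq K$. Every geodesic from $\bar o$ to a point of $L$ passes uniformly close to $m_L$. There are finitely many possibilities for $m_L$, so we can treat each pair $(m_L,m_{L'})$ separately. Let $p\in F_L$ and $q\in F_{L'}$, and let $\kappa$ be a large constant, independent of $\rho$.

If $d_Y(m_L,m_{L'})\leq\kappa$, then~\eqref{eq:product} shows that $\Pi_o(p,q)$ is at least $2\rho$ minus a constant independent of $\rho$. So the truncation equals $R$.

Otherwise $L\neq L'$, and by thinness of triangles every geodesic from a point of $L$ to a point of $L'$ passes uniformly close to $m_L$. So there is a finite set of vertices $\Omega$, depending only on $\bar o$ and $\rho$, that meets every minimizing path between such points. Therefore
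\begin{equation}\label{eq:min}
c_\theta(L,L')=\min_{m\in\Omega}\big(c_\theta(L,m)+c_\theta(m,L')\big),
\end{equation}
where $c_\theta(L,m)$ and $c_\theta(m,L')$ denote minima over the line.

Put $e_\theta(L)=c_\theta(L,L_0)+|\bar o-u_{L_0}(L)|$. By~\eqref{eq:lines}, for each $m\in\Omega$ the differences $c_\theta(L,m)-e_\theta(L)$ and $c_\theta(m,L')-e_{-\theta}(L')$ are bounded functions of one variable. So $c_\theta(L,L')-e_\theta(L)-e_{-\theta}(L')$ has finite type, and so does the set of $m$ attaining the minimum in~\eqref{eq:min}. Since $e_1(L)-e_{-1}(L)=2\tau(L,L_0)$ is bounded, $\tau(L,L')$ has finite type.

The points of $L$ nearest to $L'$ are exactly the points of $L$ nearest to some $m$ that attains the minimum in~\eqref{eq:min} for $\theta=0$. The points of $L$ nearest to any $m\in\Omega$ are at bounded distance from $u_L(L_0)$. Hence, after orienting the lines arbitrarily, $u_L(L')-u_L(L_0)$ has finite type. The same holds with $L$ and $L'$ exchanged.

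By~\eqref{eq:metric},
\begin{align*}
\Pi_o(p,q)={}&K_1+\big[e_0(L)+e_0(L')-c_0(L,L')\big]\\
&+\big[|\bar p-u_L(L_0)|-|\bar p-u_L(L')|\big]+\big[|\bar q-u_{L'}(L_0)|-|\bar q-u_{L'}(L)|\big]\\
&+\big[|a+\tau(L,L_0)|+|b-\tau(L_0,L')|-|b-a-\tau(L,L')|\big],
\end{align*}
where $a=s(p)-s(o)$ and $b=s(q)-s(o)$. The first bracket has finite type. For each of the finitely many values of $u_L(L')-u_L(L_0)$, the second bracket is a bounded function of $p$; so it has finite type, and so does the third. For each value $t$ of $\tau(L,L')$, the last bracket differs from the function $\Pi_0(a+t,b)$ of the line by bounded functions of one variable. So its truncations have finite type, and the lemma follows.
\end{proof}

\begin{rem}\label{rem:extension}
Every extension $E$ of a non-elementary hyperbolic group by an infinite cyclic normal subgroup $Z$ is Helly. Indeed, let $E'$ be the preimage of a maximal two-ended subgroup of $E/Z$. It is virtually $\Z^2$, so by Maschke's theorem it has an infinite cyclic normal subgroup $Z'$ with $Z\cap Z'=\{1\}$. This subsection used only $G_v$, $Z_v$, and the pairs $Z_w\lhd G_{vw}$. We can replace these with $E$, $Z$, and the conjugates of $Z'\lhd E'$, and apply Proposition~\ref{prop:criterion} to the resulting block.
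\end{rem}

\subsection{Gluing the blocks}
Two adjacent blocks share a plane, on which their metrics agree. We give $X$ the glued metric. That is, if $e_0,\dots,e_n$ is a geodesic edge path in $T$ with $p_0\in F_{e_0}$ and $p_n\in F_{e_n}$, then $d(p_0,p_n)$ is the minimum of $\sum_id(p_{i-1},p_i)$ over all $p_i\in F_{e_i}$ with $0<i<n$. This metric is $G$--invariant and takes values in $\frac12\Z$. Its balls are finite, since distinct planes are at distance at least $1$.

For an edge $vw$, the \emph{$v$--side} is the union of $F_{vw}$ and the planes of all edges in the component of $T-vw$ containing $v$. By induction on $n$, every point of $X$ has a gate in every plane, obtained by composing the gate maps of blocks. If $\gate$ is the gate map to $F_{vw}$, and $x,y$ lie on opposite sides, then
\begin{equation}\label{eq:sides}
d(x,y)=d(x,\gate x)+d(\gate x,\gate y)+d(\gate y,y).
\end{equation}

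Given a vertex $v$, each $x\in X$ lies on the $u$--side of $vu$ for exactly one neighbor $u$. We say that $x$ is \emph{beyond} $u$, and we write $x^v$ for its gate in $F_{vu}$. Then $d(x,p)=d(x,x^v)+d(x^v,p)$ for all $p\in B_v$. If $x,y$ are beyond distinct neighbors, then
\begin{equation}\label{eq:beyond}
d(x,y)=d(x,x^v)+d(x^v,y^v)+d(y^v,y).
\end{equation}

\begin{lem}\label{lem:global_type}
The space $X$ has finite type.
\end{lem}

\begin{proof}
We show by induction on $R$ that $\min\{R,\Pi_o\}$ has finite type for all $o$. For $R\leq0$ it is constant. Let $o\in F_{vw}$. For $x,y$ on opposite sides we have $\Pi_o(x,y)=\Pi_o(\gate x,\gate y)$ by~\eqref{eq:sides}. So it suffices to consider pairs on one side, say the $v$--side.

By~\eqref{eq:beyond}, we have $\Pi_o(x,y)=\Pi_o(x^v,y^v)$ unless $x,y$ are beyond the same neighbor $u\neq w$. In that case, if $o_u$ is the gate of $o$ in $F_{vu}$, then
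\[\Pi_o(x,y)=2d(o,o_u)+\Pi_{o_u}(x,y),\]
and the same formula holds for $x^v,y^v$. For all but finitely many $u$ we have $2d(o,o_u)\geq R$, so the truncations at $(x,y)$ and $(x^v,y^v)$ both equal $R$. For the remaining $u$ we use the inductive hypothesis at $o_u$, since $d(o,o_u)\geq1$. All other pairs are covered by Lemma~\ref{lem:block_type}.
\end{proof}

\begin{lem}\label{lem:global_helly}
The space $X$ is coarsely Helly.
\end{lem}

\begin{proof}
Let $S\subset X$ be finite and let $r(x)+r(y)\geq d(x,y)$ on $S$. Choose $C_1$ satisfying Lemma~\ref{lem:narrow} for all blocks. Fix an edge $vw$ with gate map $\gate$, and put $a(x)=r(x)-d(x,\gate x)$. The \emph{excess} of $x,y\in S$, possibly equal, is $d(\gate x,\gate y)-a(x)-a(y)$. By~\eqref{eq:sides}, pairs on opposite sides have excess at most $0$.

\begin{claim}
At most one side of $vw$ contains a pair with excess greater than $2C_1$.
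\end{claim}

We first deduce the lemma. Direct each edge towards the side containing such a pair, if there is one. Directed paths do not backtrack and always head towards a point of the finite set $S$, so some vertex $v$ has no outgoing edge. Put $r'(x)=r(x)-d(x,x^v)$. Then
\[d(x^v,y^v)\leq r'(x)+r'(y)+2C_1\qquad\text{for all }x,y\in S.\]
For points beyond distinct neighbors this follows from~\eqref{eq:beyond}, and for points beyond the same neighbor it follows from the choice of $v$. By Lemma~\ref{lem:block_helly}, there are a uniform $C_2$ and a point $p\in B_v$ with $d(p,x^v)\leq r'(x)+C_2$ for all $x\in S$. Hence $d(p,x)\leq r(x)+C_2$.

To prove the claim, let $x_1,x_2$ lie on the $v$--side and have excess greater than $2C_1$. We check that the $L_{vw}$--coordinates of their gates differ by at most $C_1$. Neither point lies in $F_{vw}$, since such a point is on both sides. If they are beyond the same neighbor $u$ of $v$, then both coordinates equal $u_{L_{vw}}(L_{vu})$. Otherwise consider
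\[d(x_1,\gate x_1)+d(\gate x_1,\gate x_2)+d(\gate x_2,x_2)-d(x_1,x_2).\]
This is at least the excess, and by~\eqref{eq:beyond} it is unchanged when each $x_i$ is replaced with $x_i^v$. So Lemma~\ref{lem:narrow} applies.

If $y_1,y_2$ on the $w$--side also have excess greater than $2C_1$, then similarly the $L_{wv}$--coordinates of their gates differ by at most $C_1$. The triangle inequality in each coordinate of the plane gives
\begin{align*}
d(\gate x_1,\gate x_2)+d(\gate y_1,\gate y_2)&\leq d(\gate x_1,\gate y_1)+d(\gate x_2,\gate y_2)+4C_1\\
&\leq a(x_1)+a(y_1)+a(x_2)+a(y_2)+4C_1.
\end{align*}
So the two excesses sum to at most $4C_1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmi:helly}]
By Lemmas~\ref{lem:global_type} and~\ref{lem:global_helly}, Proposition~\ref{prop:criterion} applies to the action of $G$ on $X$.
\end{proof}

\subsection{Three-manifolds}
\begin{proof}[Proof of Corollary~\ref{cori:3mfld}]
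A finitely generated relatively hyperbolic group is Helly if and only if its peripheral subgroups are Helly \cite[Thms~1.1 and~1.3]{OV}. In particular, $\pi_1M$ is Helly if and only if the groups of all prime summands are. We go through the possibilities for a prime summand given by geometrization.

For the geometries $S^3$, $S^2\times\R$, and $\mathbb H^3$, the group is hyperbolic. For $\mathbb H^2\times\R$ and $\widetilde{\mathrm{SL}}_2(\R)$ we use Remark~\ref{rem:extension}, and for graph manifolds we use Theorem~\ref{thmi:helly}. The group of a mixed manifold is hyperbolic relative to the groups of its maximal graph submanifolds and of the JSJ tori between hyperbolic pieces \cite{Dah}. Each of these groups is admissible, or as in Remark~\ref{rem:extension}, or the cocompactly cubulated group of a torus or a Klein bottle. So all these summands have Helly groups.

A flat $3$--manifold group is Helly if and only if its holonomy is conjugate into the symmetry group of the cube \cite{Hoda}. The orientable holonomy groups are the trivial group, $\Z/2$, $\Z/3$, $\Z/4$, $(\Z/2)^2$, and $\Z/6$. Only the last fails to be a group of rotations of the cube.

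Virtually abelian groups are biautomatic \cite{ECH}, and so are free products of biautomatic groups \cite{GS}. Hence $\pi_1M$ is biautomatic if there is no Nil or Sol summand. If there is such a summand, then $\pi_1M$ is not automatic \cite[Thm~12.4.7]{ECH}, and so is neither biautomatic nor Helly.
\end{proof}

\end{document}
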